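\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem*{rem}{Remark}
\newtheorem*{assumptions}{Assumptions}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}
\newcommand{\EE}{\mathbb E}\newcommand{\PP}{\mathbb P}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\BB}{\mathbb B}\newcommand{\TT}{\mathbb T}
\newcommand{\Cc}{\mathcal C}\newcommand{\Gg}{\mathcal G}\newcommand{\Ll}{\mathcal L}
\newcommand{\Rr}{\mathcal R}\newcommand{\Ee}{\mathcal E}\newcommand{\hh}{\mathsf h}
\newcommand{\one}{\mathbf 1}\newcommand{\mm}{\mathbf m}\newcommand{\ba}{\mathbf a}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\dist}{dist}

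\title{A local law at logarithmically weak disorder and GOE statistics for the Anderson model on cubes and long boxes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the Anderson model with coupling $\lambda$ on a box of $N$ sites in $\ZZ^D$, $D\ge2$. We prove a local law down to the scale $(\log N)^C/N$. We deduce that at every fixed bulk energy, with finitely many exceptions, the rescaled eigenvalues converge to the ${\rm Sine}_1$ process. On cubes of side $L$ this holds for all $(L\log L)^{-1/2}\le\lambda\le(\log L)^{-C}$. On $n\times d$ boxes it holds up to the predicted localization length $n=d\lambda^{-2}$, apart from a power of the logarithm. Bernoulli potentials are allowed. Earlier GOE results for this model concerned non-explicit sequences of very long planar boxes shorter than the mean free path.
\end{abstract}

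\tableofcontents

\section{Introduction and results}

This paper is about the eigenvalues of the random matrix
\[
H=H_0+\lambda v\qquad\text{on}\qquad \BB=\prod_{j=1}^D\{1,\dots,L_j\},\quad D\ge2 .
\]
Here $H_0$ is the adjacency matrix of the box, with a fixed weight $r_j>0$ on the edges in direction $j$, and $v$ is diagonal with independent identically distributed entries $v_x$. We write
\[
N=|\BB|,\qquad n=\max_jL_j,\qquad d=\min_jL_j,\qquad \ell=\log N .
\]
Valk\'o and Vir\'ag \cite{VV} found sequences of planar boxes along which the eigenvalues have GOE statistics. Sadel and Vir\'ag \cite[Theorem 1.2]{SV} extended this to almost every energy in the spectrum. Both proofs end with a diagonal argument that gives no bound on $n$ in terms of $d$. Both need $\lambda^2n\to0$, so the box is shorter than the mean free path $\lambda^{-2}$. Problem~1 of \cite{VV} asks whether $n=O(d^q)$ is possible, perhaps with $q=1$. Problem~2 asks for higher dimensions. One would like to know more.

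\begin{question}
Do GOE statistics appear on squares and cubes, and do they persist when the box is much larger than the mean free path?
\end{question}

We show that they do, for side lengths up to $\exp(\lambda^{-c})$.

\medskip
Let us compare this with other work. Sadel \cite{Sa} obtained GOE statistics for a deformed Laplacian on thin boxes. For the Anderson model itself, diffusion slightly beyond the kinetic time was proved in \cite{ESY}. Black, Drogin and Hern\'andez \cite{BDH} obtained a diffusive limit for the resolvent with Gaussian potential down to $\im z=\lambda^{2+\kappa}$, where $\kappa<2/13$ for $D=2$ and $\kappa<2/9$ for $D=3$. See \cite{Fu} for a block version. Much more is known when each site carries a large random block, as for band matrices and block Anderson models \cite{YY,DYYY,LY,Yin}. For uniform potentials at fixed disorder, recent preprints establish absolutely continuous spectrum for $D\ge3$ \cite{O1}, pure point spectrum for $D=2$ \cite{O2}, and GOE statistics on random regular graphs \cite{O3}. These do not concern level statistics on lattice boxes, and we do not use them.

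We switch on the potential while moving the spectral parameter along a characteristic, as in \cite{vSW,YY}. The difficulty is that there is only one random variable per site. Direct estimates of the resolvent $G$ then lose a constant factor each time $\im z$ is halved. Two observations remove this loss. First, regard $|G_{xy}|^2$ as the conductances of an electrical network. Every error term is small \emph{relative to the Dirichlet form} of this network, so effective resistances can be followed through all scales. Second, the errors in $G_{xx}$ are propagated by the matrix $(G_{xy}^2)$, which is small on $\ell^2$ although not on $\ell^\infty$.

Several tools are borrowed. The $\ell^4$ norm of the resolvent and matrix concentration play a central role in \cite{BDH}. The evolution of $|G_{xy}|^2$, combined with the Ward identity, is the first level of the loop hierarchy of \cite{YY}. Combining a flow with a moment comparison is the idea of the zigzag strategy \cite{ER}, and our trace exponential comes from matrix concentration \cite{Tr}. The last step is a form of the noise explosion of \cite{VV}, followed by the theorem of Landon, Sosoe and Yau \cite{LSY}.

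\subsection{The local law}

Let $e(p)=\sum_j2r_j\cos p_j$, and let
\[
R(x;z)=\int\frac{e^{ipx}}{e(p)-z}\,\frac{dp}{(2\pi)^D}
\]
be the free Green function of $\ZZ^D$. We call $E$ \emph{regular} if $|E|<2\sum_j r_j$, $E\ne0$, and $E$ is not of the form $\sum_j\pm2r_j$. Put $m=R(0;E+i0)$ and $a=\im m=\pi\rho(E)$, where $\rho(E)>0$ is the free density of states.

\begin{assumptions}
The energy $E$ is regular, $\EE v_x=0$, $\EE v_x^2=1$, and $\EE|v_x|^3$ is bounded. We let $N\to\infty$ with
\begin{equation}\label{range}
\frac1{d\,\ell}\;\le\;\lambda^2\;\le\;\ell^{-C_0}\min\Big(1,\frac N{n^2}\Big).
\end{equation}
\end{assumptions}

Constants $C,c>0$ depend on $D$, the $r_j$, the third moment bound, and a compact set of regular energies containing $E$. We write $X\lesssim Y$ for $X\le\ell^CY$. We fix a large constant $\alpha_0$, then $\alpha\ge\alpha_0$, and put $\theta=\ell^{-10\alpha}$ and $r_*=\theta^{-C}$ with $C$ large. The constant $C_0$ is chosen last. Thus $\lambda^c$, $1/d$ and $\lambda^2n^2/N$ are smaller than any power of $\ell$ that occurs. The exponents hidden in $\lesssim$ do not depend on $\alpha_0,\alpha,C_0$.

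An event is \emph{overwhelming} if it fails with probability $O(N^{-k})$ for every $k$. Vectors are identified with diagonal matrices, $G_x$ is the $x$-th column of $G$, and $\circ$ is the entrywise product. The projection onto constant vectors is $\Pi_0$, and $\Pi=1-\Pi_0$. For a resolvent $G$, which is complex symmetric, we put
\[
A=\im G,\qquad U=G\circ G,\qquad T=G\circ\bar G=\re U+2A\circ A .
\]
Proposition~\ref{free} provides deterministic numbers $m_x$. They satisfy $|m_x-m|\le\theta$ outside a boundary layer $\partial$ of at most $\theta N$ sites.

\begin{theo}\label{LL}
Suppose in addition that $|v_x|\le C\lambda^{-9/10}$. Let $t\in[\lambda^2/2,2\lambda^2]$ and $z=E'+i\eta$, where $|E'-E|\le\lambda^2$ and $\ell^{\alpha_0}/N\le\eta\le\lambda^2$. Put $G=(H_0+\sqrt t\,v-z)^{-1}$ and $K=\min(N\eta,\ell^\alpha)$. With overwhelming probability, for all $x,y$,
\begin{equation}\label{ll1}
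|G_{xy}|\le C,\qquad|G_{xx}-m_x|\lesssim K^{-1/2},\qquad |G_{xy}|\lesssim K^{-1/2}\ \text{ if }|x-y|>r_* .
\end{equation}
If $N\eta\le\ell^\alpha$, then also
\begin{equation}\label{ll2}
\|\eta U\|+\|\eta T-a\Pi_0\|\le CK^{-1/10}.
\end{equation}
\end{theo}

\subsection{The GOE limit}

\begin{theo}\label{GOE}
There is a constant $C_0$ with the following property. Under the assumptions above, and if
\begin{equation}\label{tail}
N\,\PP(|v_x|>\lambda^{-9/10})\to0,
\end{equation}
the eigenvalue process of $N\rho(E)(H-E)$ converges in law to the ${\rm Sine}_1$ process of unit intensity. Moreover, with probability tending to one, all normalized eigenvectors with eigenvalues in a fixed neighbourhood of $E$ satisfy $\|\psi\|_\infty^2\le\ell^{C}/N$.
\end{theo}

\begin{rem}
{\rm (i)} Condition \eqref{tail} is automatic if $v_x$ has a fixed law with an exponential moment. Five moments suffice if $N\lambda^{9/2}\to0$.

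{\rm (ii)} Squares and cubes are allowed, for instance with $\lambda^2n$ constant. This answers Problem~1 of \cite{VV} with $q=1$, and Problem~2 as far as the GOE limit is concerned.

{\rm (iii)} Take $D=2$, $n=\lfloor d\sqrt{\log d}\rfloor$ and $\lambda^2=1/(d\ell)$. Then $n\gg d$ and $\lambda^2n\to0$. This recovers \cite[Theorem 1.2]{SV} along an explicit sequence, at every regular energy, now with the normalization $N\rho(E)$.

{\rm (iv)} In the plane the localization length is predicted to be of order $d\lambda^{-2}$ on a strip and $\exp(c\lambda^{-2})$ on $\ZZ^2$. If so, the upper bound in \eqref{range} is optimal for $D=2$ except for the value of $C_0$.

{\rm (v)} For $D\ge3$ one expects the theorem at a small \emph{fixed} $\lambda$. We do not prove this: our estimates are uniform over all sites, and their errors add up over $\log N$ scales. Nor do we treat $\lambda^2<1/(d\ell)$. That lower bound is needed for the estimates on the free operator.
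\end{rem}

Section~\ref{s2} contains an abstract criterion. Section~\ref{s3} derives the evolution equations, and Section~\ref{s4} applies the criterion to them. Theorem~\ref{GOE} is proved in Section~\ref{s5}. The estimates on $H_0$ are in the Appendix.

\section{A criterion for matrix functions to stay small}\label{s2}

We consider functions of a time $s\in[0,t]$ and a potential $V\in\mathbb R^\BB$. Put
\[
\partial_w=\frac{\partial}{\partial V_w},\qquad \Ll=\partial_s+\frac12\sum_w\partial_w^2,\qquad \eta=\eta_*+t-s,\qquad\zeta_0=\lambda^{1/20},
\]
where $1/N\le\eta_*\le\lambda^2$. Let $v$ and $t$ be as in Theorem~\ref{LL}.

\begin{prop}\label{crit}
Consider at most $N^3$ Hermitian matrix functions $X(s,V)$ of dimension at most $2N$, rational in $V$ and smooth in $s$. Call $(s,V)$ \emph{good} if all $X$ are defined there and $\|X\|\le1$. Suppose that the good set is closed and that $\|X(0,0)\|\le\ell^{-2}$. Suppose that at every good point each $X$ satisfies:
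\begin{itemize}
\item[\rm(i)] $\|\Ll X+SX+XS^*\|\le C\ell^{-4}/\eta$ for some $S$ with $S+S^*\ge0$.
\item[\rm(ii)] $\|\sum_w(\partial_wX)^2\|\le C\ell^{-6}/\eta$.
\item[\rm(iii)] For all complex $|\zeta_w|\le\zeta_0$, the increments $Y_w=X(V+\zeta_we_w)-X(V)$ exist, and for unit vectors $u$,
\[
\|Y_w\|\le\ell^{-3},\qquad \Big\|\sum_wY_wY_w^*+Y_w^*Y_w\Big\|\le\frac{\ell^{-6}}\eta,\qquad\sum_w|\langle u,Y_wu\rangle|\le\frac{\ell^{-3}}\eta .
\]
\end{itemize}
Then $(t,\sqrt t\,v)$ is good with overwhelming probability.
\end{prop}

\begin{proof}
For Hermitian $X$ and $\|Y\|\le1$ we have
\begin{equation}\label{dyson}
|\Tr e^{X+Y}-\Tr e^X(1+Y)|\le\Tr e^X(YY^*+Y^*Y).
\end{equation}
Indeed, the $k$-th Dyson term is $1/k!$ times an average of $\Tr(e^{s_1X}Y\cdots e^{s_kX}Y)$ over $s_i\ge0$ with $\sum s_i=1$. By the three lines theorem, this trace is at most $\|Y\|^{k-2}\|e^{X/2}Y\|_\HS\|Ye^{X/2}\|_\HS$ for $k\ge2$.

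Let $\Phi=\sum_X\Tr\cosh(\ell^2X)$, with $\Phi=\infty$ if some $X$ is undefined. Let $u_*=e^{\ell^2}/8$, so that points with $\Phi\le4u_*$ are good. Choose a smooth concave $\varphi$ with $\varphi(u)=u$ for $u\le u_*/2$, constant for $u\ge u_*$, and with $u^j|\varphi^{(j)}(u)|\le C\varphi(u)$ for $j\le3$. Then $\Psi=\varphi(\Phi)$ is smooth.

The terms with $S$ contribute $-\ell^2\Tr[X\sinh(\ell^2X)(S+S^*)]\le0$ to $\Ll\Phi$. So (i), (ii), \eqref{dyson} and concavity give $\Ll\Psi\le C\ell^{-2}\eta^{-1}\Psi$ everywhere. By (iii) and \eqref{dyson}, at a good point
\[
\sup_{|\zeta|\le\zeta_0}|\Phi(V+\zeta e_w)-\Phi(V)|\le\omega_w\Phi(V),\qquad\omega_w\le\tfrac12,\qquad\sum_w\omega_w\le\frac1\eta .
\]
Cauchy's estimate then gives, with real $\zeta$,
\[
\sum_w\sup_{|\zeta|\le\zeta_0/2}|\partial_w^3\Psi(V+\zeta e_w)|\le C\zeta_0^{-3}\eta^{-1}\Psi(V).
\]
This also holds if $V$ is not good. In that case no such $V+\zeta e_w$ has $\Phi\le u_*$, so the left side vanishes.

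By Taylor's formula, for $s\le2\lambda^2$,
\begin{equation}\label{stein}
|\EE\,v_w\phi(\sqrt s\,v_w)-\sqrt s\,\EE\,\phi'(\sqrt s\,v_w)|\le Cs\sup_{|y|\le C\lambda^{1/10}}|\phi''(y)| .
\end{equation}
Applying this to $\partial_w\Psi$ and summing over $w$, we get
\[
\frac d{ds}\EE\Psi(s,\sqrt s\,v)\le C(\ell^{-2}+\lambda\zeta_0^{-3})\,\eta^{-1}\,\EE\Psi(s,\sqrt s\,v).
\]
Since $\int ds/\eta\le\ell$, we have $\EE\Psi(t,\sqrt t\,v)\le CN^4$. Markov's inequality finishes the proof.
\end{proof}

\section{Evolution equations and estimates}\label{s3}

Fix $t$ and $z=E'+i\eta_*$ as in Theorem~\ref{LL}. Let $\mm=(m_x)$, $\ba=\im\mm$, $h=t-s$, and
\[
G=(H_0+V-z-h\mm)^{-1},\qquad\nu=\eta_*+h\ba,\qquad f=\diag G-\mm,\qquad b=\diag A .
\]
The Ward identity reads $A=\bar G\nu G\ge0$. In particular $T\nu=b$. The \emph{conductance matrix} is $\Cc=\nu b-\nu T\nu$. For real $g$ its quadratic form is
\[
\Cc(g)=\frac12\sum_{x,y}\nu_x\nu_yT_{xy}(g_x-g_y)^2\asymp\eta^2\|[g,G]\|_\HS^2 .
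\]
We write $\Cc^{-1}$ for its inverse on $\one^\perp$. Let $G^0,\Cc_0,\nu_0$ be the values at $s=0$, $V=0$, and let $\nabla$ be the discrete gradient on $\BB$.

\begin{prop}\label{free}
There are $m_x$ with $\im m_x\ge c$ and $|m_x-m|\le C\dist(x,\BB^c)^{-c}$ such that:
\begin{itemize}
\item[\rm(a)] $|G^0_{xx}-m_x|\le\lambda^c$ and $|G^0_{xy}|\le C(1+|x-y|)^{-c}+\lambda^c$.
\item[\rm(b)] $\|G^0\circ G^0\|+\|G^0_x\|_4^4\le\lambda^{-2+c}$.
\item[\rm(c)] $\|\nabla g\|^2\lesssim\lambda^{-2}\Cc_0(g)$. Also $\Cc_0^{-1}\le(1+\theta)(\ba\nu_0)^{-1}+\Gg$ on $\one^\perp$, for a matrix $\Gg\ge0$ with $|\Gg_{xy}|\le\theta$.
\end{itemize}
\end{prop}

The proof is in the Appendix. Let $\Delta_w$ be the diagonal matrix with entries $G_{xw}$, and put $U^w=\Delta_wG\Delta_w$. From $\partial_wG=-G_wG_w^\top$ we obtain
\begin{equation}\label{evol}
\begin{aligned}
\Ll G&=GfG, &\Ll f&=Uf, &\partial_wf&=-Ue_w,\\
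\Ll U&=U^2+2G\circ(GfG),&\Ll T&=T^2+2\re[\bar G\circ(GfG)],&\partial_wU&=-2U^w,
\end{aligned}
\end{equation}
and $\partial_wT=-2\re\Delta_w\bar G\Delta_w$. Define
\[
\Rr=(1-hU)^{-1},\qquad F=\Rr f,\qquad\Gamma=\Cc_0^{-1}+\Pi\big[(\ba\nu)^{-1}-(\ba\nu_0)^{-1}\big]\Pi .
\]
Then $\partial_s\Gamma=\Pi\nu^{-2}\Pi$, and $\Gamma\le(1+\theta)(\ba\nu)^{-1}+\Gg$ on $\one^\perp$.

With $K=\min(N\eta_*,\ell^\alpha)$ we use the thresholds
\[
\beta=\ell^{10}K^{-1/2},\qquad\Lambda_1=\ell^{20}K^{-1/2},\qquad\Lambda=\ell^{30}K^{-1/2},\qquad\delta=K^{-1/10}.
\]
We apply Proposition~\ref{crit} to the functions
\begin{equation}\label{Xs}
\frac{G_{xy}-G^0_{xy}}\Lambda,\qquad\frac{F_x}{\Lambda_1},\qquad\frac{\eta^{1/2}Te_x}\beta,\qquad\frac{\eta U}\delta,\qquad\frac{\Gamma^{-1/2}(\Cc^{-1}-\Gamma)\Gamma^{-1/2}}\delta .
\end{equation}
Each of the first four, say $Z$, stands for its Hermitian dilation $\left(\begin{smallmatrix}0&Z\\Z^*&0\end{smallmatrix}\right)$. \emph{In the rest of this section $(s,V)$ is a good point.}

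\begin{lemma}\label{basic}
We have $|G_{xy}|\le C$, with $|G_{xy}|\le2\Lambda$ if $|x-y|>r_*$. Moreover $\|f\|_\infty\le C\Lambda_1$, and
\begin{gather*}
\|G\|+\|T\|_{\infty\to\infty}\le C\eta^{-1},\qquad\|G_x\|_2^2\le C\eta^{-1},\qquad\|G_x\|_4^4\le\beta^2\eta^{-1},\\
\|G\|_{2\to4}=\|G\|_{4/3\to2}\le C\eta^{-3/4},\qquad T\ge-\delta/\eta,\qquad\|\Rr\|\le2,\qquad\|\Rr\|_{\infty\to\infty}\le C\ell .
\end{gather*}
\end{lemma}

\begin{proof}
The entry bounds and $\|f\|_\infty\le2\Lambda$ follow from Proposition~\ref{free}(a). The Ward identity and $\nu\asymp\eta$ give the first two displayed bounds. The third is $\|G_x\|_4^4=\|Te_x\|^2$. The fourth follows by interpolation between $\|G\|_{2\to2}$ and $\|G\|_{2\to\infty}$. Since $A\circ A\ge0$, we have $T\ge\re U\ge-\delta/\eta$.

Next, $\|hU\|\le\delta$, and entrywise $hT\ba\le b\le(1+C\Lambda)\ba$. Hence $\|(hU)^k\|_{\infty\to\infty}\le C$ for $k\le\ell$. For $k>\ell$ this norm is at most $\sqrt N\delta^k$. Summing gives the bounds on $\Rr$. Finally, $f=(1-hU)F$.
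\end{proof}

In particular, for any vector $g$,
\begin{equation}\label{GgG}
\|GgG_x\|_2\le C\|g\|_\infty\eta^{-3/2},\qquad\|GgG_x\|_4\le C\|g\|_\infty\eta^{-5/4}.
\end{equation}
We also have $\Cc^{-1}\le C/\eta+2\Gg$ on $\one^\perp$. By duality, any $g$ with $\Cc(g)\le1$ is a constant plus $C\eta^{-1/2}\phi_1+\sqrt2\,\Gg^{1/2}\phi_2$ with $\|\phi_i\|\le1$. Thus
\begin{equation}\label{split}
g={\rm const}+g^1+g^2,\qquad\|g^1\|_2^2\le C/\eta,\qquad\|g^2\|_\infty^2\le2\theta .
\end{equation}
The next lemma is the key estimate.

\begin{lemma}\label{cond}
We have $\Ll\Cc=-\Cc\nu^{-2}\Cc+\mathcal D$, where
\[
\pm\mathcal D\le C\Lambda\eta^{-1}\Cc,\qquad\text{and}\qquad\sum_w(\partial_w\Cc)\Cc^{-1}(\partial_w\Cc)\le C\Lambda\eta^{-1}\Cc .
\]
\end{lemma}

\begin{proof}
Write $g_x-g_y=(g_x-g_w)-(g_y-g_w)$. The term $T^2$ in \eqref{evol} and the derivative $\partial_s\nu=-\ba$ together contribute
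\[
\sum_w(b_w-\im m_w)\sum_x\nu_xT_{xw}(g_x-g_w)^2-\|\nu^{-1}\Cc g\|^2
\]
to $\Ll\Cc(g)$. The double sum is $O(\Lambda/\eta)\Cc(g)$. The term with $f$ contributes at most $C\eta^2\|[g,G]\|_\HS\|[g,GfG]\|_\HS$. This is $O(\Lambda/\eta)\Cc(g)$ too, because $[g,GfG]=[g,G]fG+Gf[g,G]$.

For the second claim put $u^w_x=G_{xw}(g_x-g_w)$, so that $\sum_w\|u^w\|^2\le C\eta^{-2}\Cc(g)$. By symmetry in $x,y$ and the Ward identity,
\[
\langle\tilde g,\partial_w\Cc\,g\rangle=-2\re\sum_x\nu_xu^w_x\big[\tilde g_xA_{xw}-(\bar G\nu\tilde gG_w)_x\big].
\]
Let $\Cc(\tilde g)\le1$ and split $\tilde g$ as in \eqref{split}. The constant contributes nothing. The part $\tilde g^2$ contributes at most $C(\theta\eta)^{1/2}\|u^w\|$. For $\tilde g^1$ we use $|A_{xw}|\le|G_{xw}|$ and
\[
\|\bar G\nu\tilde g^1G_w\|_2\le C\eta\|G\|_{4/3\to2}\|\tilde g^1\|_2\|G_w\|_4\le C\beta^{1/2}\eta^{-1/2}.
\]
Altogether,
\[
|\langle\tilde g,\partial_w\Cc\,g\rangle|^2\le C\eta\big(\Lambda\|u^w\|^2+\|u^w\circ G_w\|^2\big)\le C\eta\Big(\Lambda\|u^w\|^2+\sum_{|x-w|\le r_*}(g_x-g_w)^2\Big).
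\]
Summed over $w$, the last sum is at most $Cr_*^{D+2}\|\nabla g\|^2$. From $\Cc^{-1}\le2\Cc_0^{-1}+C/\eta$ and Proposition~\ref{free}(c) we get $\|\nabla g\|^2\lesssim\Cc(g)/\eta$. As $\eta\le3\lambda^2$, the total is at most $\Lambda\eta^{-2}\Cc(g)$. Taking the supremum over $\tilde g$ for each $w$ proves the claim.
\end{proof}

\begin{lemma}\label{T3}
We have $\eta^2(T^3)_{xx}+\eta^3\|T^2e_x\|^2\le C(\delta\beta^2+K^{-1})$. If $s=t$ and $N\eta\le\ell^\alpha$, then $\|\eta T-a\Pi_0\|\le C\delta$.
\end{lemma}

\begin{proof}
Let $\mu=\nu b$ and $P=\mu^{-1/2}\nu T\nu\mu^{-1/2}$. Then $P\le1$, and the unit vector $\phi$ proportional to $\mu^{1/2}\one$ satisfies $P\phi=\phi$. As forms on $\phi^\perp$,
\begin{equation}\label{Pbd}
P\le(1-P)^{-1}-1=\mu^{1/2}\Cc^{-1}\mu^{1/2}-1\le C\delta+2\mu^{1/2}\Gg\mu^{1/2}.
\end{equation}
Put $y=Te_x$ and $u=\mu^{1/2}\nu^{-1}y$, so that $(T^3)_{xx}=\langle u,Pu\rangle$. We have $\|u\|^2\le C\beta^2\eta^{-2}$ and $\|\mu^{1/2}u\|_1\le C/\eta$. Hence $\langle u,\phi\rangle^2\le C\eta^{-2}/(N\eta)$. The component $u^\perp$ orthogonal to $\phi$ also satisfies $\|\mu^{1/2}u^\perp\|_1\le C/\eta$. Now \eqref{Pbd} and $|\Gg_{xy}|\le\theta$ bound $(T^3)_{xx}$. Since $-\delta/\eta\le T\le C/\eta$, we also have $\|Ty\|^2\le C\eta^{-1}(\langle y,Ty\rangle+\delta\eta^{-1}\|y\|^2)$.

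For the last claim, $\|\mu^{1/2}\Gg\mu^{1/2}\|\le CN\eta\theta\le\delta$ and $P\ge-C\delta$. So $\|P-\phi\phi^\top\|\le C\delta$, which means $\eta T=bb^\top/\sum_xb_x+O(\delta)$. Finally, $\|b-a\one\|^2\le CN\Lambda^2$.
\end{proof}

\begin{lemma}\label{Flem}
We have $|\Ll F_x|\le C\ell\beta/\eta$ and $\sum_w|\partial_wF_x|^2\le C\ell^2\beta^2/\eta$.
\end{lemma}

\begin{proof}
Put $\xi^w=Ue_w+2hU^wF$, that is, $\xi^w_y=G_{yw}(G+2hGFG)_{yw}$. This is symmetric in $y,w$. By \eqref{GgG} and $\Lambda_1^2\le\beta$ we have $\|\xi^w\|_2\le C\beta\eta^{-1/2}$.

Now $\partial_wF=-\Rr\xi^w$. Minkowski's inequality and the symmetry give
\[
\sum_w|\partial_wF_x|^2\le\|\Rr\|_{\infty\to\infty}^2\max_y\|\xi^y\|_2^2 ,
\]
which is the second bound. In $\Ll F$ the terms $\Rr(-U+hU^2)\Rr f$ and $\Rr Uf$ cancel, leaving
\[
\Ll F=2h\,\Rr\Big[(G\circ GfG)F+\sum_wU^w\Rr\xi^w\Big].
\]
By \eqref{GgG}, $\|G\circ GfG\|_{\infty\to\infty}\le C\Lambda_1\eta^{-2}$. Furthermore,
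\[
\sum_w|(U^w\Rr\xi^w)_y|\le\sum_w|G_{yw}|\,(T^2)_{yw}^{1/2}\,\|\Rr\xi^w\|_2\le C\eta^{-3/2}\cdot\beta\eta^{-1/2}.
\]
This gives the first bound.
\end{proof}

\section{Proof of Theorem~\ref{LL}, the local law}\label{s4}

We check the hypotheses of Proposition~\ref{crit} for the functions \eqref{Xs}. The good set is closed, since $\Rr$ and $\Cc^{-1}$ are bounded on it. The initial bounds follow from Proposition~\ref{free}, with the bound on $\Rr$ obtained as in Lemma~\ref{basic}.

\medskip\noindent\emph{Conditions (i) and (ii).}
For $G_{xy}$ we have $|(GfG)_{xy}|\le C\Lambda_1/\eta$ and $\sum_w|\partial_wG_{xy}|^2=(T^2)_{xy}\le\beta^2/\eta$. For $F_x$ we use Lemma~\ref{Flem}. For $Te_x$, \eqref{evol} and \eqref{GgG} give
\[
\|\Ll Te_x\|\le\|T^2e_x\|+C\beta^{1/2}\Lambda_1\eta^{-3/2},\qquad\sum_w\|\partial_wTe_x\|^2\le4(T^3)_{xx},
\]
and we use Lemma~\ref{T3}. For $U$ we have $\|\Ll U\|\le C(\delta^2+\Lambda_1)\eta^{-2}$ and
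\[
\sum_w\|U^wg\|^2\le\sum_w\|G_w\|_4^2\,\|G\|_{2\to4}^2\,\|\Delta_wg\|^2\le C\beta\eta^{-3}\|g\|^2 .
\]
The same bound holds for the adjoints, as $U^w$ is symmetric. Differentiating the prefactors $\eta^{1/2}$ and $\eta$ produces terms with a positive scalar $S$.

For the last function, Lemma~\ref{cond} gives
\[
\pm\Ll(\Cc^{-1}-\Gamma)\le C\Lambda\eta^{-1}\Gamma,\qquad\sum_w(\Gamma^{-1/2}\partial_w\Cc^{-1}\Gamma^{-1/2})^2\le C\Lambda/\eta .
\]
Differentiating the factors $\Gamma^{-1/2}$ produces $S=-(\partial_s\Gamma^{-1/2})\Gamma^{1/2}$, and $S+S^*=\Gamma^{-1/2}(\partial_s\Gamma)\Gamma^{-1/2}\ge0$. Dividing by the thresholds gives (i) and (ii) in all five cases, because $K\ge\ell^{\alpha_0}$.

\medskip\noindent\emph{Condition (iii).}
A superscript $\zeta$ denotes the analytic continuation to $V+\zeta e_w$. We have $G^\zeta=G-\tau G_wG_w^\top$ and $\bar G^\zeta=\bar G-\tilde\tau\bar G_w\bar G_w^\top$ with $|\tau|,|\tilde\tau|\le2\zeta_0$. Hence
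\begin{align*}
U^\zeta-U&=-2\tau U^w+\tau^2Ue_w(Ue_w)^\top,\\
T^\zeta-T&=-\tau\Delta_w\bar G\Delta_w-\tilde\tau\bar\Delta_wG\bar\Delta_w+\tau\tilde\tau\,Te_w(Te_w)^\top .
\end{align*}
Both increments $Y$ satisfy
\begin{equation}\label{dom}
|\langle g,Y\tilde g\rangle|\le C\zeta_0\eta^{-1}\|\Delta_wg\|\,\|\Delta_w\tilde g\| .
\end{equation}
Call increments \emph{dominated} if $|\langle g,Y_w\tilde g\rangle|^2\le\Omega_w(g)\Omega_w(\tilde g)$ for nonnegative forms with $\Omega_w\le\lambda^c$ and $\sum_w\Omega_w\le\lambda^c/\eta$. This implies (iii). Recall that $\zeta_0$ beats all our thresholds. Since $\|\Delta_w\|\le C$ and $\sum_w\Delta_w^*\Delta_w\le C/\eta$, the increments of the first and fourth functions in \eqref{Xs} are dominated.

For $Te_x$ we have $\|(T^\zeta-T)e_x\|\le C\zeta_0|G_{xw}|\eta^{-1/2}$, which gives the first two bounds in (iii). The third follows from
\[
\sum_w|G_{xw}|\,|(G\bar\Delta_xu)_w|+\sum_wT_{xw}|(Tu)_w|\le C\eta^{-3/2}\|u\| .
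\]

For $\Cc=\nu b-\nu T\nu$, use \eqref{dom} and $|b_x^\zeta-b_x|\le C\zeta_0T_{xw}$. Since $\Cc^\zeta\one=0$, we obtain
\[
|\langle g,(\Cc^\zeta-\Cc)\tilde g\rangle|^2\le C\zeta_0^2\,\Omega_w(g)\Omega_w(\tilde g),\qquad\Omega_w(g)=\eta\min_k\|\Delta_w(g-k)\|^2 .
\]
By \eqref{split}, $\Omega_w\le C\,\Cc$. The choice $k=g_w$ gives $\sum_w\Omega_w\le C\eta^{-1}\Cc$. With $\hat\Omega_w=\Cc^{-1/2}\Omega_w\Cc^{-1/2}$, the Neumann series shows that
\[
(\Cc^\zeta)^{-1}-\Cc^{-1}=\Cc^{-1/2}\hat\Omega_w^{1/2}Z\,\hat\Omega_w^{1/2}\Cc^{-1/2},\qquad\|Z\|\le C\zeta_0 .
\]
As $\Cc^{-1}\le2\Gamma$, the increments of the fifth function are dominated.

Finally, $F^\zeta-F=\Rr q^w$ with $q^w=-\tau Ue_w+h(U^\zeta-U)F^\zeta$. By \eqref{dom}, $\Rr^\zeta$ exists and $\|F^\zeta-F\|_2\le C\eta^{-1/2}$. Hence
\[
|(GF^\zeta G)_{yw}|\le|(GFG)_{yw}|+C\eta^{-1/2}(T^2)_{yw}^{1/2}.
\]
The right side is at most $C/\eta$, and its squares sum over $w$ to at most $C\eta^{-3}$. Since
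\[
((U^\zeta-U)F^\zeta)_y=G_{yw}\big[-2\tau(GF^\zeta G)_{yw}+\tau^2G_{yw}(GF^\zeta G)_{ww}\big],
\]
we get $|q^w_y|\le C\zeta_0$ and $\sum_w|q^w_y|\le C\zeta_0/\eta$. Applying $\Rr$ costs a factor $C\ell$. So the increments of the second function are dominated.

\medskip
By Proposition~\ref{crit}, $(t,\sqrt t\,v)$ is good with overwhelming probability. Lemmas~\ref{basic} and~\ref{T3} give the theorem.\qed

\section{Application to eigenvalue statistics}\label{s5}

By \eqref{tail} we may truncate $v_x$ at $\lambda^{-9/10}$. Recentering and normalizing shifts $E$ by $o(1)$ and changes $\lambda^2$ to $t_*=\lambda^2(1+o(1))$. Our estimates are locally uniform in $E$ and $\rho$ is continuous. So we may assume that $H=H_0+\sqrt{t_*}\,v$ with $v$ as in Theorem~\ref{LL}. The eigenvector bound then follows from \eqref{ll1}, the inequality $\psi(x)^2\le\eta\im G_{xx}(E_\psi+i\eta)$, and a union bound over a grid of energies.

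It remains to prove the ${\rm Sine}_1$ limit. Fix the scales
\[
K_3=\ell^{4\alpha_0},\qquad K_2=K_3^{10},\qquad K_1=K_2^{500},\qquad K_0=K_1^2,
\]
and choose $\alpha$ with $\ell^\alpha\ge K_0^2$. Let $B_t$ be a diagonal matrix of independent Brownian motions. We first study
\[
H(t)=H_0+\sqrt{t_*-s_0}\,v+B_t,\qquad 0\le t\le s_0=K_0/N,
\]
and remove the Gaussian part at the end. Theorem~\ref{LL} applies to each $H(t)$ after a negligible truncation of $B_t$. All quantities below are polynomially bounded in $N$. We therefore use overwhelming bounds inside expectations without comment.

\subsection{Consequences of the local law}

We use the matrix Bernstein inequality \cite{Tr}. If $Z_x$ are independent centered Hermitian $N\times N$ matrices with $\|Z_x\|\le k$ and $\|\sum\EE Z_x^2\|\le\sigma^2$, then
\[
\PP\Big(\Big\|\sum Z_x\Big\|\ge u\Big)\le2Ne^{-u^2/(2\sigma^2+ku)}.
\]
For Gaussian multiples of fixed matrices this holds with $k=0$ in the exponent. For $Z_x=V_x\,\hh^{-1/2}e_xe_x^\top\hh^{-1/2}$ with $\hh>0$, one can take
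\begin{equation}\label{var}
\sigma^2=\EE V_x^2\cdot\|\hh^{-1}\|\max_x(\hh^{-1})_{xx}.
\end{equation}

\begin{lemma}\label{count}
Let $H'$ be a matrix as in Theorem~\ref{LL}, and let $\mu_x$ be its spectral measure at $x$. The following hold with overwhelming probability.

{\rm(a)} If $|E'-E|\le\lambda^2$, $\zeta\ge\ell^{\alpha_0}/N$ and $\hh=|H'-E'|+\zeta$, then $(\hh^{-1})_{xx}\lesssim1$.

{\rm(b)} If $\ell^{\alpha_0}\le K'\le\ell^\alpha$ and $I\subset[E-\lambda^2,E+\lambda^2]$ is an interval, then
\[
\big|\mu_x(I)-\pi^{-1}|I|\im m_x\big|\lesssim|I|K'^{-1/2}+K'/N .
\]
\end{lemma}

\begin{proof}
A grid argument makes all bounds uniform in the spectral parameter. For (a), a dyadic decomposition reduces the claim to $\im G_{xx}(E'+i\eta)\lesssim1$ for $\zeta\le\eta\le1$. For $\eta\le\lambda^2$ this is \eqref{ll1}.

For $\eta\ge\ell^6\lambda^2$ put $\hh_0=|H_0-E'|+\eta$. The eigenvectors of $H_0$ are bounded by $CN^{-1/2}$, and $\eta\ge1/d$. So comparison with an integral over momenta gives $(\hh_0^{-1})_{xx}\le C\ell$. By \eqref{var}, $\|\hh_0^{-1/2}(H'-H_0)\hh_0^{-1/2}\|\le1/4$. Hence $|G_{xx}|\le C(\hh_0^{-1})_{xx}$. Intermediate values of $\eta$ are covered because $\eta\im G_{xx}$ increases with $\eta$.

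For (b), integrate \eqref{ll1} over $I$ at height $\eta=K'/N$. The Poisson smoothing of $1_I$ differs from $1_I$ at $u$ by at most $C\eta/(\eta+\dist(u,\partial I))$. Now use (a).
\end{proof}

We also need an elementary fact. Let $\hh=|H'-E|+\zeta$ and $\|\hh^{-1/2}W\hh^{-1/2}\|\le1/2$. If $\psi$ is a unit eigenvector of $H'+W$ with eigenvalue within $C\zeta$ of $E$, then
\begin{equation}\label{energy}
\langle\psi,\hh\psi\rangle\le C\zeta .
\end{equation}
Indeed, $\|\hh^{1/2}\psi\|\le\|\hh^{-1/2}(H'-E)\psi\|+\zeta^{1/2}\le\frac12\|\hh^{1/2}\psi\|+C\zeta^{1/2}$. By \eqref{var} and Lemma~\ref{count}(a), this applies to an independent Gaussian potential $W$ of variance $s\ge\ell^{\alpha_0}/N$, with $\zeta=\ell^Cs$.

\subsection{Fourth moments of eigenvectors}

For real vectors define the symmetric tensor
\[
\kappa(u_1,u_2,u_3,u_4)=N\sum_xu_1(x)u_2(x)u_3(x)u_4(x)-\sum\langle u_i,u_j\rangle\langle u_k,u_l\rangle,
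\]
where the last sum runs over the three pairings. Let $t_2=s_0-K_3/N$. Let $P$ be the spectral projection of $H(t_2)$ onto $[E-r,E+r]$, where $r=K_2/N$.

\begin{prop}\label{wick}
With probability tending to one, the restriction of $\kappa$ to the range of $P$ has Hilbert--Schmidt norm at most $1/K_2$.
\end{prop}

We first get a weak version at the scale $K_1$, and then show that it improves as the window shrinks. In this subsection
\[
G=(H(t)-z_t)^{-1},\qquad z_t=E+ir+(t_2-t)m,\qquad\eta=\im z_t,\qquad K=N\eta,
\]
with $\delta=K^{-1/10}$ and $f=\diag G-m$. Then $dG=GfG\,dt-G\,dB\,G$ and $\dot\eta=-a$. Let $t_1$ be the time at which $K=K_1$, and let $\eta_1,\delta_1$ be the values of $\eta,\delta$ then. By Theorem~\ref{LL}, for $p=2,4,6$,
\begin{equation}\label{sharp}
\|f\|_p^p+\|G_x\|_p^p\lesssim NK^{-p/2},\qquad\|T\|_\HS=\|U\|_\HS\lesssim\frac1\eta,\qquad\Big\|A\circ A-\frac a{2\eta}\Pi_0\Big\|\le\frac{C\delta}\eta .
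\end{equation}

\begin{lemma}\label{weak}
At time $t_1$ we have $\EE\langle\kappa,A^{\otimes4}\kappa\rangle\lesssim\delta_1N^2\eta_1^{-2}$.
\end{lemma}

\begin{proof}
Expanding $\kappa$ gives
\[
N^{-2}\langle\kappa,A^{\otimes4}\kappa\rangle=\sum_{x,y}A_{xy}^4-\frac6N\sum_x(A^2)_{xx}^2+\frac{3(\Tr A^2)^2+6\Tr A^4}{N^2}.
\]
Since $\diag A^2=(A\circ A)\one$, by \eqref{sharp} this equals $\sum A_{xy}^4-3a^2/(4\eta^2)+O(\delta\eta^{-2})$. By It\^o's formula the drift of $\sum A_{xy}^4$ is
\[
\tfrac32\Tr(T-\re U)(T^2-\re U^2)+4\sum_{x,y}A_{xy}^3\im(GfG)_{xy}.
\]
Insert $T=a\eta^{-1}\Pi_0+(T-a\eta^{-1}\Pi_0)$ in the trace. Every term other than $\frac32a^3\eta^{-3}$ has one factor of norm $O(\delta/\eta)$ and two of Hilbert--Schmidt norm $\lesssim1/\eta$.

Moreover, $\|GfG\|_\HS^2=\eta^{-2}\langle f,(A\circ A)f\rangle\lesssim\eta^{-4}$ and $\sum A_{xy}^6\lesssim N^2K^{-3}$. So the second sum is $\lesssim K^{-1/2}\eta^{-3}$. At time $0$ we have $\sum A_{xy}^4\lesssim\eta_1^{-2}K_1^{-2}$. Integrating gives $\EE\sum A_{xy}^4\le3a^2/(4\eta_1^2)+\ell^C\delta_1\eta_1^{-2}$ at time $t_1$.
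\end{proof}

Let $X$ be a real symmetric matrix, known at time $t_1$, with $\|X\|\le N^2$. Put
\[
Y=\Tr(AXAX),\qquad u=\diag(GXG),\qquad u'=\diag(GX\bar G).
\]

\begin{lemma}\label{cons}
We have
\[
\EE Y(t_2)\lesssim\EE\Big[Y+\eta\|u\|^2+\eta\|u'\|^2+(\Tr XA)^2\Big]_{t=t_1}+\theta N^2\EE\|X\|^2+N^{-10}.
\]
\end{lemma}

\begin{proof}
Call the right side $\mathsf i$. Let $\mathsf y,\mathsf u,\mathsf t$ be the suprema over $[t_1,t_2]$ of $\EE Y$, $\eta\EE(\|u\|^2+\|\Pi u'\|^2)$ and $\EE(\Tr XA)^2$. Note that $\eta\|\Pi_0u'\|^2=(\Tr XA)^2/K$.

With $Z=GXG$,
\[
du=Uu\,dt+2\diag(GfZ)\,dt-2\diag(G\,dB\,Z).
\]
The equation for $u'$ has $Tu'$ in place of $Uu$, and the analogous terms with $Z=GX\bar G$. In both cases $\|Z\|_\HS^2=Y/\eta^2$ and $|Z_{xw}|\le C\|X\|/\eta$. By \eqref{sharp} and \eqref{ll1},
\[
\|\diag(GfZ)\|^2\le\max_x\|G_x\|_4^2\|f\|_4^2\|Z\|_\HS^2\lesssim\frac Y{K\eta^3},\qquad\sum_{x,w}|G_{xw}Z_{xw}|^2\lesssim\frac{Y/K+\theta N^2\|X\|^2}{\eta^2}.
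\]
Also $\|U\|+\|\Pi T\|\le C\delta/\eta$. Minkowski's inequality and the It\^o isometry give
\[
\mathsf u\lesssim\mathsf i+K_2^{-1/5}(\mathsf u+\mathsf t)+K_2^{-1}\mathsf y .
\]
Next, $d\Tr XA=\im\sum_xu_x(f_x\,dt-dB_x)$ and $\|f\|_2\lesssim\eta^{-1/2}$. Hence $\mathsf t\lesssim\mathsf i+\mathsf u$.

Finally, the drift of $Y$ is at most
\[
\tfrac12(\|u\|^2+\|u'\|^2)+2\sum_w|f_w|\,\|A^{1/2}XG_w\|^2 .
\]
The squared norms in the last sum add up to $Y/\eta$, and each is at most $C\|X\|^2\eta^{-2}$. Treating $w\in\partial$ separately, we get $\mathsf y\lesssim\mathsf i+\mathsf u+\mathsf t+K_2^{-1/2}\mathsf y$. For large $\alpha_0$, the three inequalities imply $\mathsf y\lesssim\mathsf i$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{wick}]
Let $J=K_2^{10}$. Let $\phi_i$ be the eigenvectors of $H(t_1)$ with eigenvalues within $J\eta_1$ of $E$, and let $P_1$ project onto their span. At time $t_1$ we have $P_1\le CJ^2\eta_1A$, and hence $P_1\circ P_1\le CJ^4\eta_1^2A\circ A$. We apply Lemma~\ref{cons} to the matrices
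\[
X^{ij}=\kappa(\cdot,\cdot,\phi_i,\phi_j)=N\,\phi_i\circ\phi_j-\delta_{ij}-\phi_i\phi_j^\top-\phi_j\phi_i^\top
\]
and sum over $i,j$. We claim that each term on the right contributes $\lesssim J^4\delta_1N^2$.

For $Y$ this is Lemma~\ref{weak}. Next,
\[
u=NU\Pi(\phi_i\circ\phi_j)+O(\eta_1^{-2})\,\phi_i\circ\phi_j,
\]
and likewise for $u'$ with $T$ in place of $U$. Since $\sum_{i,j}(\phi_i\circ\phi_j)(\phi_i\circ\phi_j)^\top=P_1\circ P_1$, we get from \eqref{sharp}
\[
\eta_1\sum_{i,j}\|u\|^2\le CJ^4\big(N^2\eta_1^3\|U\|_\HS^2\|\Pi(A\circ A)\Pi\|+N/\eta_1\big)\lesssim J^4\delta_1N^2 .
\]
With $g=\Pi\diag A$ we have $\Tr X^{ij}A=N\langle\phi_i,g\phi_j\rangle-2\langle\phi_i,A\phi_j\rangle$. The squares sum to at most
\[
CJ^4N^2\eta_1^2\langle g,(A\circ A)g\rangle+C\Tr A^2\lesssim J^4\delta_1N^2 .
\]
Finally, $\|X^{ij}\|$ and $\Tr P_1$ are at most $CJ^2K_1$, so the term with $\theta$ is negligible. This proves the claim.

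Let $\psi_k$ be the eigenvectors spanning the range of $P$. At time $t_2$ we have $P\le2rA$. Therefore
\[
\EE\sum_{k,l,i,j}\kappa(\psi_k,\psi_l,\phi_i,\phi_j)^2\lesssim r^2J^4\delta_1N^2=K_2^{-8}.
\]
There are $O(K_2)$ vectors $\psi_k$, and the matrix $\kappa(\psi_k,\psi_l,\cdot,\cdot)$ has norm $O(K_2)$. By \eqref{energy}, $\|(1-P_1)\psi_k\|^2\lesssim1/J$. So replacing $\psi_k$ by $P_1\psi_k$ in the last two arguments of $\kappa$ causes an error of squared Hilbert--Schmidt norm $\lesssim K_2^6/J=K_2^{-4}$. Markov's inequality concludes the proof.
\end{proof}

\subsection{Limiting GOE statistics}

We use the following form of \cite[Theorem 2.2]{LSY}. Let $\mathsf V$ be a deterministic diagonal $M\times M$ matrix with $\|\mathsf V\|\le1$, and let $m_{\mathsf V}$ be the Stieltjes transform of its empirical spectral measure. Let $W$ be a GOE matrix with entries of variance $1+\delta_{ij}$. Suppose, for a fixed $\sigma>0$, that
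\[
M^{\sigma-1}\le g\le M^{-\sigma},\qquad \mathsf G\le M^{-\sigma},\qquad M^\sigma g\le\tau\le M^{-\sigma}\mathsf G^2,
\]
and that $c\le\im m_{\mathsf V}(x+iy)\le C$ for $|x|\le\mathsf G$ and $g\le y\le10$. Let $\rho_\tau$ be the density of the free convolution of this measure with the semicircle law of variance $\tau$. Then, for $|x|\le\mathsf G/2$, the correlation functions of $M\rho_\tau(x)(\mathsf V+\sqrt{\tau/M}\,W-x)$ converge vaguely to those of ${\rm Sine}_1$. In particular the eigenvalue process converges in law.

\begin{prop}\label{div}
The eigenvalue process of $N\rho(E)(H(s_0)-E)$ converges to ${\rm Sine}_1$.
\end{prop}

\begin{proof}
Condition on $H'=H(t_2)$ satisfying Theorem~\ref{LL}, Lemma~\ref{count} and Proposition~\ref{wick}. Then $H(s_0)=H'+V$, where $V$ is a Gaussian potential of variance $s=K_3/N$. Put
\[
Q=1-P,\qquad D_P=P(H'-E)P,\qquad G^Q=(Q(H'-E)Q)^{-1},\qquad\hh=|H'-E|+\zeta .
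\]
Write $\|Z\|_\hh=\|\hh^{-1/2}Z\hh^{-1/2}\|$. We take $\zeta=\ell^Cs$, so that $\|V\|_\hh\le1/4$ by \eqref{var}. All estimates below hold with probability tending to one.

\emph{Step 1: the block $PVP$.}
On symmetric matrices, the covariance of $\sqrt{N/s}\,PVP$ is $\Sigma+\kappa$. Here $\Sigma\ge2$ is the covariance of $W+\xi$, where $W$ is a GOE matrix and $\xi$ an independent standard normal scalar. As $\|(\Sigma+\kappa)^{1/2}-\Sigma^{1/2}\|_\HS\le\|\kappa\|_\HS$, there is a coupling with
\[
\|PVP-\sqrt{s/N}\,(W+\xi)\|_\hh\lesssim K_2^{-1}.
\]

\emph{Step 2: the Schur complement.}
As in \eqref{var}, $\|QVQ\|_\hh\lesssim(s/r)^{1/2}$. So for $|u|\le s$ the block $Q(H'+V-E-u)Q$ is invertible. The Schur complement of this block is
\[
\mathcal S(u)=D_P-u+PVP-PVG^QVP+O_\hh\big(\ell^C(s/r)^{1/2}\big),
\]
where $O_\hh$ refers to the norm $\|\cdot\|_\hh$. The mean of $VG^QV$ is $s\diag G^Q$. By Wick's formula,
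\[
\EE\|VG^QV-s\diag G^Q\|_\hh^2\le Cs^2\sum_{x,y}(G^Q_{xy})^2(\hh^{-1})_{xx}(\hh^{-1})_{yy}\lesssim\frac{s^2N}r=K_3^{-8}.
\]
Next, $G^Q_{xx}-\re(H'-E-ir)^{-1}_{xx}$ is the integral against $\mu_x(E+dy)$ of
\[
\chi(y)=\frac{1_{|y|>r}}y-\frac y{y^2+r^2}.
\]
This function is odd, has total variation $O(1/r)$, and satisfies $|\chi(y)|\le r^2/|y|^3$ for $|y|>r$. On $|y|>rK_2^{1/10}$ use Lemma~\ref{count}(a). On the rest, integrate by parts and use Lemma~\ref{count}(b) with $K'=K_2^{2/3}$. The result is $|G^Q_{xx}-\re m_x|\lesssim K_2^{-1/5}$.

Replacing $m_x$ by $m$ on $\partial$ costs at most $Cs\sum_{x\in\partial}(\hh^{-1})_{xx}\lesssim\theta K_3$. Altogether, for $|u|\le s$,
\[
\|\mathcal S(u)-(\hat H-u)\|_\hh\le\varepsilon\lesssim K_3^{-2},\qquad\hat H=D_P+\sqrt{s/N}\,(W+\xi)-s\re m .
\]

\emph{Step 3: comparison of eigenvalues.}
The number of eigenvalues of $H(s_0)-E$ below $u$ equals the number of negative eigenvalues of $\mathcal S(u)$, plus a constant independent of $u\in[-s,s]$. Up to that constant, it lies between the counting functions of $\hat H\pm\varepsilon P\hh P$. As $y$ runs through $[-\varepsilon,\varepsilon]$, \eqref{energy} shows that the eigenvalues of $\hat H+yP\hh P$ in $[-2s,2s]$ move with speed at most $C\zeta$. Since $N\varepsilon\zeta\lesssim1/K_3\to0$, it suffices to prove the proposition for $\hat H$ in place of $H(s_0)-E$.

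\emph{Step 4: the limit.}
Let $\mathsf V=D_P/r$ and $M=\Tr P$. Lemma~\ref{count}(b) with $K'=K_3^{1/4}$ gives $M=(2+o(1))\rho(E)K_2$. Put $g=K_2^{-19/20}$ and $\mathsf G=K_2^{-1/100}$. After an integration by parts, the same lemma gives
\[
m_{\mathsf V}(w)=\frac12\int_{-1}^1\frac{dy}{y-w}+o(1)\qquad\text{for }|\re w|\le\mathsf G,\ \ g\le\im w\le10 .
\]
We have $\hat H/r=\mathsf V+\sqrt{\tau/M}\,W-x$, with $\tau=Ms/(Nr^2)\asymp K_2^{-9/10}$ and a shift $x=O(\tau)$ independent of $W$. So the cited theorem applies.

The map $w\mapsto x+\tau m_{\mathsf V}(w)$ sends a disc of radius $o(\tau)$ around $x+i\pi\tau/2$ into itself. Its fixed point there is the solution of the subordination equation for the free convolution. Hence $\rho_\tau(x)\to1/2$, and $M\rho_\tau(x)/r=(1+o(1))N\rho(E)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{GOE}]
Let $\phi\ge0$ be smooth with compact support. Put
\[
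\Theta(V)=\exp\big(-\Tr\phi(N(H_0+V-E))\big),\qquad V^u=\sqrt{t_*-u}\,v+B_u,\quad0\le u\le s_0 .
\]
Theorem~\ref{LL} and Lemma~\ref{count}(a) apply to each $V^u$. They show that, with overwhelming probability, $|G_{ww}(E+i\eta)|\lesssim1$ for all $\eta\ge\ell^{\alpha_0}/N$. By the rank-one formula this persists when $V_w$ is changed by $O(\lambda^{1/10})$. So does the resulting bound on $(\hh^{-1})_{ww}$.

Hence, for $|z-E|\le C/N$ and $y=N|\im z|$, we have $|G_{ww}(z)|\le K_3/y$ and $|(G^2)_{ww}(z)|\le NK_3/y^2$. Now $\partial_w^j\Tr G=(-1)^jj!\,(G^2)_{ww}G_{ww}^{j-1}$. The Helffer--Sj\"ostrand formula therefore gives $|\partial_w^3\Theta|\le C_\phi K_3^3$ at all these points.

In $\frac d{du}\EE\Theta(V^u)$ the second order terms cancel, by \eqref{stein} and It\^o's formula. What remains is $O(\lambda NK_3^3)$. Thus
\[
|\EE\Theta(V^0)-\EE\Theta(V^{s_0})|\le C_\phi\lambda K_0K_3^3\to0 .
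\]
So $H$ and $H(s_0)$ have the same limiting Laplace functional, and Proposition~\ref{div} completes the proof.
\end{proof}

\appendix
\section{The free resolvent}

We prove Proposition~\ref{free}. For $u$ near $E$ let $\sigma_u=\delta(e(p)-u)\,dp/(2\pi)^D$. In this appendix $\delta$ is otherwise a free small parameter, and $|q|$ is the distance from $q$ to $2\pi\ZZ^D$.

\begin{lemma}\label{fermi}
Uniformly in $q\ne0$, unit vectors $\omega$, integers $k\ge1$ and $y\in\mathbb R$, each of the sets
\[
\{|e(p+q)-e(p)|\le\delta|q|\},\qquad\{|\omega\cdot\nabla e|\le\delta\},\qquad\{|\sin(kp_j-y)|\le\delta\}
\]
has $\sigma_u$-measure at most $C\delta^c$. For $w,w'$ near $E$ in the upper half plane,
\begin{equation}\label{Rbd}
|R(x;w)|\le C(1+|x|)^{-c},\qquad|R(x;w)-R(x;w')|\le C|w-w'|^c .
\end{equation}
\end{lemma}

\begin{proof}
On $\{e=u\}$ we have $\cos p_1=\xi(p')$, where $p'=(p_2,\dots,p_D)$ and $\xi=(u-\sum_{j\ge2}2r_j\cos p_j)/2r_1$. As $u$ is regular, $\pm1$ are regular values of $\xi$. The projection of $\sigma_u$ to $p'$ has density $C(1-\xi^2)^{-1/2}$ on $\{|\xi|<1\}$, which is therefore bounded in $L^{3/2}$. So it suffices to bound the Lebesgue measure of projections. Relabelling the coordinates, this settles the third set.

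For the first set put $s_j=\sin(q_j/2)$ and $c_1=\cos(q_1/2)$. Relabel so that $|s_1|$ is maximal. Then
\[
e(p+q)-e(p)=-4r_1s_1(c_1\sin p_1+s_1\xi-\chi),\qquad\chi=-\sum_{j\ge2}\frac{r_js_j}{r_1s_1}\sin(p_j+q_j/2).
\]
On the first set we thus have $|Q(p')|\le C\delta$, where $Q=\chi^2-2s_1\xi\chi+\xi^2-c_1^2$.

Write $\xi=\xi_0+\xi_1$ with $\xi_0=u/2r_1\ne0$. Suppose $Q\equiv0$. The part of $Q$ that is odd under $p'\mapsto p'+(\pi,\dots,\pi)$ is $2\xi_0(\xi_1-s_1\chi)$. So $\xi_1=s_1\chi$, hence $\chi$ is not constant and $Q=c_1^2(\chi^2-1)+\xi_0^2$. This cannot vanish identically.

The same argument works with the ratios $s_j/s_1$ as free parameters in $[-1,1]$. By compactness, $\|Q\|_\infty\ge c$. The Remez inequality for trigonometric polynomials of degree two bounds the measure of $\{|Q|\le C\delta\}$ by $C\delta^c$. The second set is handled by letting $q\to0$.

Let $\varrho_x(u)=\int e^{ipx}d\sigma_u$ and $\hat x=x/|x|$, and take a unit vector $\omega\perp x$. The vector field $(\omega\cdot\nabla e)\hat x-(\hat x\cdot\nabla e)\omega$ preserves $\sigma_u$. Integrating by parts along it where $|\omega\cdot\nabla e|\ge\delta$ gives $|\varrho_x|\le C\delta^c+C\delta^{-2}|x|^{-1}$. Also $|\partial_u\varrho_x|\le C(1+|x|)$. So a H\"older norm of $\varrho_x$ is $O((1+|x|)^{-c})$. Up to a smooth, rapidly decaying term, $R(x;\cdot)$ is the Cauchy transform of $\varrho_x$ times a cutoff. The Plemelj--Privalov theorem gives \eqref{Rbd}.
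\end{proof}

Put $w=z+tm$, $\epsilon=\im w\asymp\lambda^2$ and $M=(H_0-w)^{-1}$. We first study $M$ and then pass to $G^0$.

\subsection{Pointwise bounds}

By the method of images, $M_{xy}=\sum_\gamma\sgn(\gamma)R(x-\gamma y;w)$. Here $\gamma$ runs over the group generated by the reflections in the hyperplanes $x_j=0$ and $x_j=L_j+1$. We have the Combes--Thomas bound $|R(x;w)|\le C\epsilon^{-1}e^{-c\epsilon|x|}$, and $\epsilon d\ge c/\ell$. So only $\ell^C$ images matter. All but $2^D$ of them are at distance at least $cd$ from $x$, and $|x-\gamma y|\ge|x-y|$.

With $k_j=\min(x_j,L_j+1-x_j)$ define
\[
m_x=\sum_{\iota\in\{0,1\}^D}(-1)^{|\iota|}R\big((2\iota_jk_j)_j;E+i0\big).
\]
By \eqref{Rbd}, part (a) holds for $M$, and $|m_x-m|\le C(\min_jk_j)^{-c}$. Lemma~\ref{fermi} gives
\[
\im m_x=\pi\int\prod_j2\sin^2(k_jp_j)\,d\sigma_E\ge c .
\]
By Plancherel's theorem and the one-dimensional Green function,
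\[
\sum_{x:\,x_1=k}|R(x;w)|^2\le C\int\Big|\Big(w-\sum_{j\ge2}2r_j\cos p_j\Big)^2-4r_1^2\Big|^{-1}dp'\le C\ell .
\]
Hence the sum of $|M_{xy}|^2$ over $y$ in any coordinate hyperplane is $\lesssim1$. Separating the sites within distance $\epsilon^{-1/4}$ of the boundary, and using $\|M_x\|^2\le C/\epsilon$ for the rest, we find
\begin{equation}\label{bdry}
\|\Xi M_x\|_2\le\epsilon^{1/2+c},\qquad\text{where }\Xi=t(\mm-m).
\end{equation}

\subsection{Two quadratic forms}

Extend a real function $g$ on $\BB$ evenly to the torus $\TT=\prod_j\ZZ/(2L_j+2)$. On the mirror hyperplanes use the value at the nearest site of $\BB$. Let $\hat g$ be the unitary Fourier transform. The matrix elements of $g$ in the sine eigenbasis of $H_0$ are
\begin{equation}\label{gpp}
g_{pp'}=|\TT|^{-1/2}\sum_{\gamma\in\{\pm1\}^D}\sgn(\gamma)\,\hat g(p-\gamma p').
\end{equation}
This formula holds for any even extension. It extends oddly to all $p,p'$ in the dual of $\TT$.

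Write $\mu_p=(e(p)-w)^{-1}$, and let $\langle\cdot\rangle$ be the average over $p$ in this dual. On a grid cell, $|\mu_p|$ varies by at most a factor $C(1+1/(\epsilon d))$. So averages are bounded by integrals up to a power of $\ell$, and up to a constant if $\epsilon d\ge1$. In particular $\langle|\mu_p|^2\rangle\lesssim1/\epsilon$. With $\delta=\epsilon^{3/4}$ we claim that
\begin{equation}\label{tr}
\langle|\mu_p\mu_{p+q}|\rangle\le\epsilon^{-1+c}\ \text{ for }|q|>\delta,\qquad\langle1_{|\sin p_j|\le C\delta}|\mu_p|^2\rangle\le\epsilon^{-1+c}.
\end{equation}
The second bound follows from Lemma~\ref{fermi}. For the first, put $k=(|q|/\epsilon)^{1/2}$. The set where $|e(p)-\re w|>k\epsilon$ carries a fraction $O(1/k)$ of $\int|\mu_p|^2$, and likewise for $p+q$. Outside these two sets, $|e(p+q)-e(p)|\le2|q|/k$, and Lemma~\ref{fermi} applies. Cauchy--Schwarz gives the claim.

\begin{lemma}\label{U0}
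We have $\|M\circ M\|\le\epsilon^{-1+c}$.
\end{lemma}

\begin{proof}
By \eqref{gpp},
\[
\langle g,(M\circ M)g'\rangle=\frac{2^{-D}}{|\TT|}\sum_\gamma\sgn(\gamma)\sum_{p,p'}\mu_p\mu_{p'}\,\hat g(p-p')\,\hat g'(p-\gamma p').
\]
Terms in which either frequency exceeds $\delta$ are controlled by Cauchy--Schwarz and \eqref{tr}. So are the remaining terms with $\gamma\ne1$, because then $|\sin p_j|\le C\delta$ for some $j$.

It remains to bound $\langle\mu_p\mu_{p+q}\rangle$ for $|q|\le\delta$. Use $(xy)^{-1}=\int_0^1(\vartheta x+(1-\vartheta)y)^{-2}d\vartheta$ and
\[
\vartheta e(p+q)+(1-\vartheta)e(p)=e(p+\vartheta q)+O(\delta^2).
\]
Up to an error $\lesssim\delta^2\epsilon^{-2}$ we obtain $\int_0^1\langle\mu_{p+\vartheta q}^2\rangle\,d\vartheta$. By Poisson summation the integrand is at most $\sum_k|\partial_wR(k;w)|$, summed over the periods $k$ of $\TT$. Only $\ell^C$ terms matter. Each is $O(\epsilon^{-1+c})$ by \eqref{Rbd} and Cauchy's estimate.
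\end{proof}

\begin{lemma}\label{C0}
Let $\Ee(g)=\epsilon^{-1}\sum_q\min(1,|q|^2/\epsilon^2)|\hat g(q)|^2$. Then $\Ee(g)\lesssim\|[g,M]\|_\HS^2$.
\end{lemma}

\begin{proof}
The quantity $\|[g,M]\|_\HS^2=4^{-D}\sum_{p,p'}|\mu_p-\mu_{p'}|^2g_{pp'}^2$ decreases when $\epsilon$ increases. At the cost of a power of $\ell$ we may thus assume $\epsilon d\ge\ell$. By \eqref{gpp}, $\|[g,M]\|_\HS^2\le C\Ee(g)$ for any even extension. Split the extension as $g^{\rm lo}+g^{\rm hi}$ at frequency $\delta$.

Fix a small constant $\delta_0$. Let $S$ be the set of $p$ with $|e(p)-\re w|\le\epsilon$ and $|\sin p_j|\ge\delta_0$ for all $j$. By Lemma~\ref{fermi}, for each $q$ the $p\in S$ with $|e(p+q)-e(p)|\ge\delta_0|q|$ have density at least $c\epsilon$ in the grid. For these $p$ we have $|\mu_p-\mu_{p+q}|\ge c\epsilon^{-1}\min(1,|q|/\epsilon)$.

Keep only the terms with $p\in S$ and $|p-p'|\le\delta$, and use
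\[
|\TT|g_{pp'}^2\ge\tfrac12|\hat g(p-p')|^2-C\sum_{\gamma\ne1}|\hat g(p-\gamma p')|^2 .
\]
For $\gamma\ne1$ the frequency $p-\gamma p'$ exceeds $\delta$. Fixing it confines some $2p_j$ to an interval of length $2\delta$, and so confines $p$ to a set of density $O(\epsilon\delta^c)$. Therefore
\begin{equation}\label{lo}
\|[g,M]\|_\HS^2\ge c\,\Ee(g^{\rm lo})-C\delta^c\,\Ee(g^{\rm hi}).
\end{equation}
On the other hand, $\|M_x\|^2\ge c/\epsilon$ and \eqref{tr} give
\[
\|[g^{\rm hi},M]\|_\HS^2\ge c\epsilon^{-1}\|g^{\rm hi}\|_{\ell^2(\BB)}^2-C\epsilon^c\,\Ee(g^{\rm hi}).
\]
By the choice of extension, $\|g^{\rm hi}\|^2_{\ell^2(\TT)}\le C\|g^{\rm hi}\|^2_{\ell^2(\BB)}+C\|\nabla g^{\rm lo}\|^2$, and $\|\nabla g^{\rm lo}\|^2\le C\epsilon\,\Ee(g^{\rm lo})$. With the upper bound for $\|[g^{\rm lo},M]\|_\HS$ we conclude that
\[
\Ee(g^{\rm hi})\le C\|[g,M]\|_\HS^2+C\Ee(g^{\rm lo}).
\]
Combining this with \eqref{lo} proves the lemma.
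\end{proof}

\begin{proof}[Proof of Proposition~\ref{free}]
We have $G^0-M=G^0\Xi M$ and $\|G^0\|\le C/\epsilon$. By \eqref{bdry}, $\|G^0_x-M_x\|\le\epsilon^{-1/2+c}$, and then $|G^0_{xy}-M_{xy}|\le\epsilon^c$. This gives (a). Lemma~\ref{U0} and the Schur test give the first bound in (b). The second follows from (a) and $\|G^0_x\|^2\le C/\epsilon$, by splitting the sum at $|x-y|=\epsilon^{-1/(2D)}$.

Since $[g,M]=(1-M\Xi)[g,G^0](1-\Xi M)$ and $\|M\Xi\|\le C$, Lemma~\ref{C0} gives $\epsilon^2\Ee(g)\lesssim\Cc_0(g)$. This implies the gradient bound in (c). By duality it also implies
\[
\Cc_0^{-1}\lesssim\epsilon^{-1}+\epsilon\mathcal K\qquad\text{on }\one^\perp .
\]
Here $\mathcal K\ge0$ is the restriction to $\BB$ of the convolution on $\TT$ with symbol $|q|^{-2}1_{q\ne0}$. The number of frequencies with $|q|\le y$ is at most $C\prod_j(1+yL_j)$, and nonzero frequencies are at least $c/n$. A dyadic summation gives $|\mathcal K_{xy}|\le C(\ell+n^2/N)$.

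To obtain the sharp constant, write $\Cc_0=\mu-W$ with $\mu=\nu b$ and $W=\nu T\nu$ at $s=0$, $V=0$. For $j\perp\one$ put $j'=W\mu^{-1}j$, so that $j'\perp\one$. Then
\[
\langle j,\Cc_0^{-1}j\rangle=\langle j,\mu^{-1}j\rangle+\langle j,\mu^{-1}j'\rangle+\langle j',\Cc_0^{-1}j'\rangle .
\]
The middle term is at most $\frac\theta2\langle j,\mu^{-1}j\rangle+\theta^{-1}\langle j',\mu^{-1}j'\rangle$. Also $\mu=\ba\nu_0(1+O(\lambda^c))$. So the inequality in (c) holds with
\[
\Gg=\ell^C\mu^{-1}W(\theta^{-1}\epsilon^{-1}+\epsilon\mathcal K)W\mu^{-1}.
\]
Each $W\mu^{-1}e_x$ is a probability vector, with squared $\ell^2$ norm at most $\epsilon^{1+c}$ by (b). Hence $\Gg_{xx}\lesssim\theta^{-1}\epsilon^c+\epsilon(1+n^2/N)$. By \eqref{range}, $\Gg_{xx}\le\theta$. As $\Gg\ge0$, all its entries obey the same bound.
\end{proof}

\end{document}
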